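\documentclass[twoside]{article}
\usepackage{amsmath,amsthm,amssymb,amscd}
\theoremstyle{plain}
\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{defi}{Definition}[section]
\theoremstyle{definition}
\newtheorem{ex}{Example}[section]
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Loc}{Loc}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\inte}{int}
\DeclareMathOperator*{\colim}{colim}

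\title{Locally acyclic sheaves and a Riemann--Roch isomorphism in algebraic $K$-theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider all sheaves of $R$-modules on a compact space which are {\em locally acyclic} over a given base, without asking for any stratification. Their algebraic $K$-groups form a {\em bivariant theory} in the sense of Fulton and MacPherson. It has a {\em Grothendieck transformation} to bivariant homology with coefficients in the spectrum $K(R)$, defined for all continuous maps.

Our main theorem identifies the two sides. For a compact ANR $X$ over a point, the group $K_n$ of this category of sheaves is $H_n(X;K(R))$. For any map of finite dimensional compact metric spaces, the transformation becomes an equivalence after localizing on the target and passing to neighborhoods of the source. In particular, fundamental classes of framed manifolds come from sheaves. They provide {\em strong orientations}, so that the covariant transformation determines the bivariant one over every polyhedron. As examples we obtain an index theorem for flat bundles in singular families, and we identify the stable $h$-cobordism space of a manifold with the $K$-theory space of its {\em acyclic} sheaves.
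\end{abstract}

\subsection*{Acknowledgements.}
The starting point of this paper is Sch\"urmann's method \cite{Sch}, which builds on work of Yokura, for recovering a bivariant transformation \cite{FM} from a covariant one by means of strong orientations. We apply it to a $K$-theoretic Riemann--Roch problem for sheaves. The model is the index theorem of Dwyer, Weiss and Williams \cite{DWW} for fiber bundles, whose bivariant nature was pointed out by Williams \cite{Wi}. We do not settle the corresponding problem for bivariant Chern classes (compare example \ref{ex:chern}).

The categorical form of local acyclicity is due to Lu and Zheng \cite{LZ}; such sheaves are called {\em suave} in \cite{HM}. Over a point it is a finiteness condition going back to Wilder, known for persistence modules as $q$-tameness. The existence of our transformation is a formal consequence of Efimov's theorem \cite{E}, and the use of that theorem in geometric topology is due to Efimov and to Bartels, Efimov and Nikolaus (see \cite{KNP}). They realize $K(R)$-homology and assembly by a large dualizable category of completed cosheaves. Earlier models use controlled algebra \cite{PW,We}. The new point here is that the ordinary $K$-theory of a small category of actual sheaves is already this homology theory. In the proof, the thickening of a sheaf and its approximation by piecewise linear sheaves are adapted from Kashiwara and Schapira \cite{KS2}.

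\section{Bivariant theories of sheaves}

We work on the category of compact Hausdorff spaces. All maps are confined and all fiber squares are independent. Fix a commutative ring, or an $E_\infty$-ring spectrum, $R$. Let $D(X)$ be the stable $\infty$-category of sheaves of $R$-module spectra on $X$. All functors, limits and colimits are derived. For $B\subset X$ locally closed, $F_B$ is the restriction of $F$ to $B$, extended by zero.

A functor is {\em strongly continuous} if it has a right adjoint which preserves colimits. We use the following known facts.
\begin{itemize}
\item {\bf (S1)} For a map $f$ of compact spaces, $f_*$ preserves colimits and satisfies base change and the projection formula. One has $D(X\times T)=D(X)\otimes_R D(T)$, and $D(X)$ is self-dual for the pairing $\Gamma(X,A\otimes B)$. See \cite{V,KNP}.
\item {\bf (S2)} Sheaves on a compact space, and their morphisms, can be described by their values on closed subsets \cite[7.3.4.9]{L}. In finite covering dimension, equivalences can be tested on stalks \cite[7.2.3.6, 7.2.1.12]{L}.
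\item {\bf (K1)} The nonconnective $K$-theory of small stable categories is additive and multiplicative, and commutes with filtered colimits. It is invariant under idempotent completion and takes Verdier quotients to cofibers. See \cite{BGT,BGT2}. We put $\kk:=K(R)$.
\item {\bf (K2)} (Efimov \cite[theorem 0.2]{E}, see also \cite{KNP}.) There is a lax monoidal functor $K^{cont}$ on dualizable stable categories and strongly continuous functors, with $K^{cont}(\Ind\mathcal C)=K(\mathcal C)$. The presheaf $Z\mapsto K^{cont}(D(Z))$ on the closed subsets of a compact space $X$ is a sheaf. The section $[R_X]$ identifies it with the constant sheaf $\kk_X$.
\end{itemize}

For $f:X\to Y$ and $F\in D(X)$ consider the functors
\[\Psi_F:=F\otimes f^*(-):D(Y)\to D(X),\qquad
\Phi_F:=f_*(F\otimes -):D(X)\to D(Y).\]

\begin{defi}
The sheaf $F$ is {\em locally acyclic} over $Y$ if $\Psi_F$ preserves products. These sheaves form a thick subcategory $\cL(f)=\cL(X\to Y)$ of $D(X)$. We write $\cL(X):=\cL(X\to pt)$.
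\end{defi}

The condition says that $\Psi_F$ has a left adjoint. By the projection formula, $\Phi_F$ is the transpose of $\Psi_F$ for the dualities in (S1). Transposition exchanges left and right adjoints among colimit preserving functors. So {\em $F$ is locally acyclic iff $\Phi_F$ is strongly continuous}.

It follows that $\cL(f)$ is essentially small. Indeed, $\Phi_F$ determines $F$, and a strongly continuous functor preserves $\kappa$-compact objects for every regular cardinal $\kappa$.

\begin{lem}\label{lem:op}
Local acyclicity is preserved by the following operations, where $f:X\to Y$ and $g:Y\to Z$.
\begin{enumerate}
\item {\bf product:} $F\otimes f^*G\in\cL(gf)$ for $F\in\cL(f)$ and $G\in\cL(g)$.
\item {\bf push-down:} $f_*F\in\cL(g)$ for $F\in\cL(gf)$.
\item {\bf pull-back:} the pull-back $F'$ of $F\in\cL(f)$ to $X\times_YY'$ is locally acyclic over $Y'$, for any map $Y'\to Y$.
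\end{enumerate}
\end{lem}

\begin{proof}
The first two claims follow from $\Psi_{F\otimes f^*G}=\Psi_F\Psi_G$ and $\Psi_{f_*F}=f_*\Psi_F$. For the third, factor $Y'\to Y$ through its graph. For a projection $Y\times T\to Y$ we have $\Phi_{F'}=\Phi_F\otimes id_{D(T)}$, which is strongly continuous. For a closed embedding $i$ with base change $i'$ we have $i'_*\Psi_{F'}=\Psi_F\,i_*$. Push-down by a closed embedding preserves and reflects products, so $\Psi_{F'}$ preserves them.
\end{proof}

The next lemma gives the geometric meaning of the definition. Call a morphism in $D(Y)$ {\em finite at $y$} if, on some neighborhood of $y$, it factors through a constant sheaf with perfect stalk.

\begin{lem}\label{lem:crit}
Let $f:X\to Y$ and $F\in D(X)$.
\begin{enumerate}
\item Suppose $F\in\cL(f)$, and let $B,B'\subset X$ be closed with $B'\subset\inte B$. Then $f_*F_B\to f_*F_{B'}$ is finite at every point of $Y$.
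\item Conversely, let $X$ have finite covering dimension. Suppose that every closed neighborhood $B$ of any point $x$ contains another one, $B'$, such that $f_*F_B\to f_*F_{B'}$ is finite at $f(x)$. Then $F\in\cL(f)$.
\end{enumerate}
\end{lem}

\begin{proof}
1. Let $\Phi^R$ be the right adjoint of $\Phi_F$, so that $\Hom(f_*F_B,M)=\Gamma_B(X,\Phi^RM)$. The natural map $\Gamma_{B'}(X,-)\to\Gamma_B(X,-)$ factors through $\Gamma_c(\inte B,-)$. Hence:
\begin{itemize}
\item[$(*)$] $\Hom(f_*F_{B'},-)\to\Hom(f_*F_B,-)$ factors through a functor which preserves colimits.
\end{itemize}
Choose a closed set $B''\subset\inte B$ with $B'\subset\inte B''$. Write $A\to A''\to A'$ for $f_*F_B\to f_*F_{B''}\to f_*F_{B'}$, and fix $y\in Y$.

The skyscraper sheaf $A'_{\{y\}}$ is a filtered colimit of skyscraper sheaves with perfect stalks. By $(*)$, the map of stalks $A''_y\to A'_y$ therefore factors through a perfect module $P$. Since $P$ is compact, $P\to A'_y$ extends to a map $P_V\to A'_V$ for some closed neighborhood $V$ of $y$. Let $Q$ be its cone.

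The map $A''\to Q$ becomes zero in $Q_{\{y\}}=\colim_{V'}Q_{V'}$, where $V'\subset V$ runs through the closed neighborhoods of $y$. By $(*)$ again, $A\to Q_{V'}$ is zero for some $V'$. So $A_{V'}\to A'_{V'}$ lifts to $P_{V'}$.

2. Fix a family $A_i\in D(Y)$ and a point $x$, and put $y=f(x)$. For $E\in D(Y)$ let $c(E)$ be the stalk at $y$ of the cone of $E\otimes\prod A_i\to\prod(E\otimes A_i)$. This is a functor of the germ of $E$ at $y$, and it vanishes on constant sheaves with perfect stalk.

Compute the stalk at $x$ of the cone of $\Psi_F(\prod A_i)\to\prod\Psi_F(A_i)$ with the neighborhoods $B\cap f^{-1}V$. By the projection formula it equals $\colim_B c(f_*F_B)$. This colimit is zero by assumption, and (S2) applies.
\end{proof}

For example, a subanalytically constructible complex with perfect stalks lies in $\cL(f)$ if it is locally acyclic in the usual sense, i.e. if $f_*F_B$ is constant near $f(x)$ for small closed balls $B$ around each $x$. This is the sheaf version of the {\em local Euler condition} of \cite{FM}. But $\cL(f)$ also contains sheaves which are not constructible, and these will be essential.

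Our two bivariant theories are
\[\bS_n(f:X\to Y):=K_n(\cL(f)),\qquad
\bH_n(f:X\to Y):=\pi_n\Hom_{\kk}(f_*\kk_X,\kk_Y).\]
The operations of $\bS$ come from lemma \ref{lem:op}, and the bivariant axioms follow from base change and the projection formula.

The theory $\bH$ is bivariant homology with coefficients in $\kk$, in the sheaf theoretic form of \cite[Part I, \S7]{FM}. Its product is the composite $g_*f_*\kk_X\to g_*\kk_Y\to\kk_Z$. Its push-down is induced by $\kk_Y\to f_*\kk_X$, and its pull-back by base change. If $X$ is homotopy dominated by a finite polyhedron, then $\bH_n(X\to pt)=H_n(X;\kk):=\pi_n(X_+\wedge\kk)$.

\begin{thm}\label{thm:ex}
There is a Grothendieck transformation $\gamma:\bS\to\bH$, induced by natural maps of spectra, which is the identity of $K_*(R)$ for $pt\to pt$.
\end{thm}

\begin{proof}
For $Z\subset Y$ closed put $X_Z=f^{-1}Z$. The assignment $(F,A)\mapsto f_*(F|_{X_Z}\otimes A)$ extends to a colimit preserving functor
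\[\Ind\cL(f)\otimes D(X_Z)\to D(Z),\]
which is $R$-linear in the second variable. Its right adjoint sends $M$ to the exact functor $F\mapsto\Phi^R_{F|X_Z}(M)$ on $\cL(f)^{op}$. This preserves colimits in $M$ by lemma \ref{lem:op}.3. So our functor is strongly continuous, and by base change it is natural in $Z$. Applying (K2) and (S2) gives a $\kk$-linear map of sheaves
\[K(\cL(f))\otimes f_*\kk_X\to\kk_Y.\]
We define $\gamma$ as its adjoint. Thus $\gamma(F)$ acts on sections over $Z$ as $K^{cont}(\Phi_{F|X_Z})$.

Compatibility with product and push-down follows by applying $K^{cont}$ to the equivalences
\[\Phi_{F\otimes f^*G}=\Phi_G\Phi_F,\qquad\Phi_{f_*F}=\Phi_F\,f^*,\]
which are natural in $F$, $G$ and $Z$.

Now let $g:Y'\to Y$ be a map, and let $f':X'\to Y'$ and $g':X'\to X$ be the base changes. A map $g^*f_*\kk_X=f'_*\kk_{X'}\to\kk_{Y'}$ is determined by its adjoint $f_*\kk_X\to g_*\kk_{Y'}$. Over $Z$, the adjoints of $\gamma(g'^*F)$ and $g^*\gamma(F)$ are induced by the functors
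\[\Phi_{g'^*F}\,g'^*\quad\mbox{and}\quad g^*\Phi_F:\ D(X_Z)\to D(g^{-1}Z).\]
These agree by base change, naturally in $F$ and $Z$. So $\gamma$ commutes with pull-back.

Finally, for $pt\to pt$ our pairing is the multiplication of $\kk$.
\end{proof}

Recall the uniqueness argument of \cite[\S1]{Sch}. Suppose that $e_Y\in\bS(Y\to pt)$ is mapped by the covariant part $\gamma_*$ to a {\em strong orientation}, i.e. multiplication by $\gamma_*(e_Y)$ is an isomorphism $\bH(X\to Y)\to\bH(X\to pt)$ for all maps $X\to Y$. Then the equation
\begin{equation}\label{eq:uniq}
\gamma_f(\alpha)\bullet\gamma_*(e_Y)=\gamma_*(\alpha\bullet e_Y)
\end{equation}
determines $\gamma_f$ from $\gamma_*$.

The usual candidate for $e_Y$, the constant sheaf on a manifold $Y$, is of no use here: its image lies in $H_0(Y;\kk)$, whereas the fundamental class has degree $\dim Y$. The next section will produce $e_Y$ in {\em higher} $K$-theory.

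\section{The isomorphism theorem}

We first prove that $K(\cL(-))$ is homotopy invariant. This is false for constructible sheaves. It comes from an Eilenberg swindle inside the interval $I=[0,1]$.

\begin{lem}\label{lem:htp}
Let $h_0,h_1:X\to X'$ be maps over $Y$ which are homotopic over $Y$. Then they induce homotopic maps $K(\cL(X\to Y))\to K(\cL(X'\to Y))$.
\end{lem}

\begin{proof}
Let $\Sigma$ be any set of dyadic intervals $J=[j2^{-n},(j+1)2^{-n})\subset I$, and put $S_\Sigma=\bigoplus_{J\in\Sigma}R_J$. We claim that $S_\Sigma\in\cL(I)$.

For a closed interval $B=[a,b]$, the module $\Gamma(B,R_J)$ is $R$ if $b\in J$, and zero otherwise. In particular $\Gamma(B,S_\Sigma)=0$ if $b=1$. If $B'=[a',b']\subset B$ and $b'<b$, then only finitely many $J$ contain both $b$ and $b'$. Hence $\Gamma(B,S_\Sigma)\to\Gamma(B',S_\Sigma)$ factors through a finite free module. The claim follows from lemma \ref{lem:crit}.2.

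Let $S$ be the sum over all dyadic intervals. Let $S'$ and $S''$ be the sums over those which are a left half, respectively a right half, of a dyadic interval. The left half of $J$ is open in $J$, so there is a cofiber sequence $S'\to S\to S''$. On the other hand,
\[S=R_{[0,1)}\oplus S'\oplus S''.\]
Therefore $[R_{[0,1)}]=0$ in $K_0(\cL(I))$, i.e. $[R_I]=[R_{\{1\}}]$. Reflecting the interval gives $[R_I]=[R_{\{0\}}]$.

By lemma \ref{lem:op}, a homotopy $h:X\times I\to X'$ over $Y$ defines a biexact functor
\[\cL(X\to Y)\times\cL(I)\to\cL(X'\to Y),\qquad(F,A)\mapsto h_*(F\boxtimes A).\]
Under the induced pairing of $K$-theory spectra, the equal classes $[R_{\{0\}}]$ and $[R_{\{1\}}]$ act as $h_{0*}$ and $h_{1*}$.
\end{proof}

Next we prove excision. Fix a compact space $Y$ and a point $y\in Y$. Give $\bR^N$ the maximum norm, and write $C^\eps$ for the closed $\eps$-neighborhood of a set $C$. Consider the categories of germs at $y$
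\[\cD:=\colim_{V,\,C}D(V\times C),\qquad
\cG(U):=\colim_{V,\,C\subset U}\cL(V\times C\to V).\]
Here $U\subset\bR^N$ is open, $V$ runs through the closed neighborhoods of $y$, and $C$ runs through compact subsets of $\bR^N$. Each $\cG(U)$ is a thick subcategory of $\cD$.

We say that a germ coming from $V\times C$ is {\em supported in $C$}. For $B\subset\bR^N$ we write $F_B$ and $R_B$ instead of $F_{V\times B}$ and $R_{V\times B}$. By lemmas \ref{lem:crit}.2 and \ref{lem:op}.3, $R_Q\in\cG(U)$ for every compact polyhedron $Q\subset U$. Hence the same holds for differences of two such polyhedra.

For a closed set $E\subset\bR^N\times\bR^N$ at bounded distance from the diagonal, put
\[F\circ E:=q_{2*}(q_1^*F\otimes R_E),\]
where $q_1,q_2:V\times\bR^N\times\bR^N\to V\times\bR^N$ are the projections. An inclusion $E'\subset E$ gives a map $F\circ E\to F\circ E'$. For a bounded continuous function $\rho:\bR^N\to[0,\infty)$ define the {\em thickening}
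\[T_\rho F:=F\circ\Delta_\rho,\qquad\Delta_\rho:=\{(x,x'):|x-x'|\le\rho(x)\}.\]
So $T_0F=F$. Let $F$ be supported in $C$, and let $0\le\rho'\le\rho\le\eps$. Then:
\begin{itemize}
\item {\bf (T1)} If $F$ is locally acyclic, so is $T_\rho F$.
\item {\bf (T2)} The cone of $T_\rho F\to T_{\rho'}F$ is supported in $(C\cap\supp(\rho-\rho'))^\eps$.
\item {\bf (T3)} If $B$ is compact and $\rho=\eps$ on $B^\eps$, then $(T_\eps F)_B\to(T_\rho F)_B$ is an equivalence.
\end{itemize}
The last two properties are immediate from base change. For the first, note that $(x,s)\mapsto(x,x+\rho(x)s)$ is a proper map from $\bR^N\times[-1,1]^N$ onto $\Delta_\rho$ whose fibers are points or cubes. Therefore
\begin{equation}\label{eq:thick}
T_\rho F=h_*(F\boxtimes R_{[-1,1]^N}),\qquad h(x,s)=x+\rho(x)s,
\end{equation}
and lemma \ref{lem:op} applies.

We will use repeatedly that a morphism vanishes in a Verdier quotient iff it factors through an object of the subcategory.

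\begin{lem}\label{lem:approx}
Let $F\in\cG(\bR^N)$ be supported in $C$, and let $\eps>0$. Decompose $\bR^N$ by the cubical grid of mesh $\eps/2$. Let $\cP\subset\cD$ be the thick subcategory generated by the $R_\tau$, where $\tau$ runs through the relatively open cells of the grid with $\bar\tau\subset C^\eps$. Then $T_\eps F\to F$ factors through an object of $\cP$.
\end{lem}

\begin{proof}
For $0<r\le\eps/2$ put $E_r:=\bigcup_\sigma\sigma^r\times\sigma$, where $\sigma$ runs through the closed $N$-cubes of the grid. Then $\Delta_0\subset E_r\subset\Delta_\eps$.

Over a cell $\tau$ in the second factor, $E_r$ equals $B_\tau^r\times\tau$, where $B_\tau$ is the union of the closed cubes containing $\tau$. Denoting by $p$ the projection to $V$, we obtain
\[(F\circ E_r)_\tau=p_*(F_{B_\tau^r})\boxtimes R_\tau.\]
This vanishes unless $B_\tau^r$ meets $C$, and in that case $\bar\tau\subset C^\eps$. For $r'<r$ we have $B_\tau^{r'}\subset\inte B_\tau^r$. So lemma \ref{lem:crit}.1 shows that
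\[(F\circ E_r)_\tau\to(F\circ E_{r'})_\tau\]
factors through $\cP$. Only finitely many cells occur.

Filter all sheaves by the skeleta of the grid. This filtration has $N+1$ graded pieces, and in $\cD/\cP$ the map $F\circ E_r\to F\circ E_{r'}$ is zero on each of them. A composite of $N+1$ such maps is therefore zero in $\cD/\cP$, by induction on the length of the filtration. The map $T_\eps F\to F$ factors through such a composite.
\end{proof}

\begin{lem}\label{lem:MV}
For open sets $U_1,U_2\subset\bR^N$, the following is a pushout square of spectra:
\[\begin{CD}
K(\cG(U_1\cap U_2)) @>>> K(\cG(U_1))\\
@VVV @VVV\\
K(\cG(U_2)) @>>> K(\cG(U_1\cup U_2))\,.
\end{CD}\]
\end{lem}

\begin{proof}
Write $\cG_{12},\cG_1,\cG_2,\cG$ for the four categories.
\begin{enumerate}
\item {\bf generation:} We show that $\cG$ is the thick subcategory $\cG'$ generated by $\cG_1$ and $\cG_2$.

Let $F$ be an object of $\cG$, supported in $C\subset U_1\cup U_2$. Choose a continuous function $\phi:\bR^N\to[0,1]$ such that
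\[C_1:=C\cap\supp\phi\subset U_1,\qquad C_2:=C\cap\supp(1-\phi)\subset U_2.\]
Choose $\eps>0$ with $C_i^{2\eps}\subset U_i$ for $i=1,2$. By (T1) and (T2), the cones of the two maps
\[T_\eps F\to T_{\eps\phi}F\to F\]
lie in $\cG_2$ and $\cG_1$ respectively. So the composite is invertible in $\cG/\cG'$.

Every cell $\bar\tau\subset C^\eps$ of the grid in lemma \ref{lem:approx} is contained in $U_1$ or in $U_2$. By that lemma the composite is also zero in $\cG/\cG'$. Hence $F\in\cG'$.

\item {\bf orthogonality:} We show that every morphism $a:F\to G$ with $F\in\cG_1$ and $G\in\cG_2$ vanishes in $\cG/\cG_{12}$.

Let $F$ and $G$ be supported in $C_1\subset U_1$ and $C_2\subset U_2$. Choose a compact polyhedron $B\subset U_1\cap U_2$ with $C_1\cap C_2\subset\inte B$. The fiber of $F\to F_B$ is supported in a compact set disjoint from $C_2$. So $a$ factors as $F\to F_B\to G$.

Choose $\eps>0$ with $B^{3\eps}\subset U_1\cap U_2$. Choose a continuous function $0\le\rho\le\eps$, supported in $B^{2\eps}$ and equal to $\eps$ on $B^\eps$. By (T1) and (T2), the map $u:T_\rho F\to F$ has its cone in $\cG_{12}$.

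Let $T_\eps F\to P\to F$ be the factorization of lemma \ref{lem:approx}. By (T3), the map $au$ equals the composite
\[T_\rho F\to(T_\rho F)_B\simeq(T_\eps F)_B\to P_B\to F_B\to G.\]
The object $P_B$ lies in the thick subcategory generated by the $R_{\tau\cap B}$, hence in $\cG_{12}$. Thus in $\cG/\cG_{12}$ we have $au=0$ with $u$ invertible, and so $a=0$.
\end{enumerate}
Put $\bar\cG=\cG/\cG_{12}$. The quotients $\bar\cG_i=\cG_i/\cG_{12}$ are full subcategories of $\bar\cG$. Any morphism from $\bar\cG_1$ to $\bar\cG_2$ is represented by a roof $F\leftarrow F'\to G$ with $F'\in\cG_1$, so it is zero by 2. Hence $\bar\cG_1$ and $\bar\cG_2$ form a semiorthogonal decomposition of a stable subcategory of $\bar\cG$. By 1., every object of $\bar\cG$ is a summand of an object of this subcategory. Now (K1) gives $K(\bar\cG)=K(\bar\cG_1)\oplus K(\bar\cG_2)$, which is equivalent to the assertion.
\end{proof}

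To state the main theorem we localize both theories on the target. For $f:X\to Y$, let $\cS_X$ be the sheaf of spectra on $Y$ associated with the presheaf
\[V\mapsto K\bigl(\cL(f^{-1}\bar V\to\bar V)\bigr),\]
and put $\cH_X:=\mathcal Hom_\kk(f_*\kk_X,\kk_Y)$. Then $\pi_n\Gamma(Y,\cH_X)=\bH_n(f)$. The construction in theorem \ref{thm:ex} gives a map $\gamma:\cS_X\to\cH_X$, natural in $X$.

We call $f$ {\em locally finitely dominated} if every point of $Y$ has a closed neighborhood $V$ with the following property. There are a finite polyhedron $Q$ and maps $f^{-1}V\to V\times Q\to f^{-1}V$ over $V$ whose composite is homotopic over $V$ to the identity. Fiber bundles with compact ANR fibers are examples.

\begin{thm}\label{thm:main}
Let $Y$ be a compact space of finite covering dimension.
\begin{enumerate}
\item If the compact space $X$ is homotopy dominated by a finite polyhedron, e.g. a compact ANR, then
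\[\gamma_*:K_n(\cL(X))\to H_n(X;K(R))\]
is an isomorphism for all $n\in\bZ$.
\item More generally, $\gamma:\cS_X\to\cH_X$ is an equivalence if $f:X\to Y$ is locally finitely dominated.
\item Let $X\subset Y\times\bR^N$ be an {\em arbitrary} compact subset, and let $X'$ run through its compact neighborhoods. Then $\gamma$ induces an equivalence $\lim_{X'}\cS_{X'}\simeq\cH_X$. In particular,
\[\bH_n(X\to Y)\cong\pi_n\lim_{X'}\Gamma(Y,\cS_{X'}).\]
\end{enumerate}
\end{thm}

Part 3 applies to every map of finite dimensional compact metric spaces, since the source embeds in some $\bR^N$.

\begin{proof}
Fix $y\in Y$. For a compact polyhedron $C$, the direct image of $\kk_{Y\times C}$ on $Y$ is constant, and its value $\Gamma(C,\kk)$ is a perfect $\kk$-module. So $\cH_{Y\times C}$ has stalk $C_+\wedge\kk$. Let $U\subset\bR^N$ be open. Taking stalks at $y$ and the colimit over all compact $C\subset U$, we obtain from $\gamma$ a natural map
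\begin{equation}\label{eq:stalk}
K(\cG(U))\to U_+\wedge\kk.
\end{equation}
We claim that (\ref{eq:stalk}) is an equivalence.

For $U=\bR^0$, the category $\cG(U)$ consists of the germs of sheaves which are locally acyclic for the identity map. By lemma \ref{lem:crit}.1, applied with $B=B'$ the whole space, such a germ is a retract of a constant germ with perfect stalk. Constant germs form a full subcategory equivalent to $\Perf(R)$, which is idempotent complete. Hence $\cG(\bR^0)=\Perf(R)$. On a constant germ $P$ we have $\Phi_P=P\otimes-$, so (\ref{eq:stalk}) is the identity of $\kk$.

A nonempty convex open set is exhausted by compact convex sets, which are contractible. So the claim for convex $U$ follows from lemma \ref{lem:htp}. It is trivial for $U=\emptyset$. Lemma \ref{lem:MV} extends it to finite unions of convex open sets, by induction on their number. Both sides commute with increasing unions, so the claim holds for all $U$.

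Now let $Q\subset\bR^N$ be a finite polyhedron. It is a retract of an open neighborhood $U$. So the stalk of $\gamma$ for $Y\times Q$ is a retract of (\ref{eq:stalk}), hence an equivalence. Maps which are homotopic over the base induce the same maps on the homotopy groups of the stalks of $\cS$, by lemma \ref{lem:htp}. The same holds for $\cH$, since $\kk_{X\times I}$ has direct image $\kk_X$ on $X$. For a locally finitely dominated map, the stalk of $\gamma$ is therefore, on homotopy groups, a retract of an isomorphism. By (S2) this proves 2. Part 1 is the case $Y=pt$.

For 3., let $O\subset Y\times\bR^N$ be open. Let $\cS_O$ and $\cH_O$ be the colimits of $\cS_{X'}$ and $\cH_{X'}$ over the compact subsets $X'\subset O$. Denote by $U\subset\bR^N$ the fiber of $O$ over $y$. Over a small neighborhood $V$ of $y$, any such $X'$ is contained in $V\times C$ for some compact $C\subset U$. Conversely, for any compact $C\subset U$ we have $V\times C\subset O$ if $V$ is small. Thus the stalk of $\cS_O\to\cH_O$ at $y$ is (\ref{eq:stalk}), and this map of sheaves is an equivalence.

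Open and compact neighborhoods of $X$ are cofinal in each other. Consequently
\[\lim_{X'}\cS_{X'}\simeq\lim_O\cS_O\simeq\lim_O\cH_O\simeq\lim_{X'}\cH_{X'}.\]
The last term is $\cH_X$, because $\colim_{X'}\kk_{X'}=\kk_X$ and proper direct images preserve colimits.
\end{proof}

\begin{cor}\label{cor:uniq}
Let $\gamma':\bS\to\bH$ be a Grothendieck transformation with covariant part $\gamma_*$. Then $\gamma'_f=\gamma_f$ for every map $f:X\to Y$ whose target is a compact Euclidean neighborhood retract, e.g. a finite polyhedron.
\end{cor}

\begin{proof}
First let the target be a closed stably framed manifold $M$ of dimension $m$. For $c:M\to pt$, the framing gives an equivalence $c^!\kk\simeq\kk_M[m]$. So the fundamental class $[M]\in H_m(M;\kk)$ is a strong orientation. By theorem \ref{thm:main}.1 there is a unique class
\[e_M\in K_m(\cL(M))\quad\mbox{with}\quad\gamma_*(e_M)=[M].\]
Now (\ref{eq:uniq}) shows that $\gamma'=\gamma$ for all maps to $M$.

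In general $Y$ is a retract of a compact smooth codimension zero submanifold $W$ of a Euclidean space. Hence it is a retract of the double $M$ of $W$, which is stably framed. Let $i:Y\to M$ and $r:M\to Y$ satisfy $ri=id$. Then for $\alpha\in\bS(f)$,
\[\gamma'(\alpha)=i^*\gamma'(r^*\alpha)=i^*\gamma(r^*\alpha)=\gamma(\alpha).\qedhere\]
\end{proof}

\section{Examples}

\begin{ex}[An index theorem for singular families]
Let $E$ be a locally constant sheaf on $X$ with perfect stalks. It lies in $\cL(id_X)$, and $\gamma$ assigns to it a class $[E]\in K(R)^0(X)=\bH_0(id_X)$. This is the usual class of a flat bundle. Indeed, such sheaves form the constant sheaf of spaces with value $\Perf(R)^\simeq$, and on constant objects $\gamma$ is the canonical map $\Perf(R)^\simeq\to\Omega^\infty K(R)$.

Let $F\in\cL(f)$. The sheaf $f_*(E\otimes F)$ lies in $\cL(id_Y)$, so it is locally constant with perfect stalks, as in the proof of theorem \ref{thm:main}. Theorem \ref{thm:ex} gives
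\[[f_*(E\otimes F)]=f_*\bigl([E]\bullet\gamma_f(F)\bigr)\quad\mbox{in }K(R)^0(Y).\]
In particular, the index depends on $E$ only through $[E]$. For a bundle of compact topological manifolds and $F=R_X$, a formula of this kind is due to Dwyer, Weiss and Williams \cite{DWW}. Here $f$ need not be a fibration. Moreover the classes compose:
\[\gamma_{gf}(F\otimes f^*G)=\gamma_f(F)\bullet\gamma_g(G).\]
\end{ex}

Our main application concerns assembly. Let $X$ be a finite polyhedron. Let $\Loc(X)$ be the category of all locally constant sheaves of $R$-modules, and $\Loc(X)^\omega$ its subcategory of compact objects. For $X$ connected, these are the modules and the perfect modules over $R[\Omega X]$.

For $F\in\cL(X)$, the functor $L\mapsto\Gamma(X,F\otimes L)$ on $\Loc(X)$ preserves colimits. It also preserves products, because over a contractible open set $F\otimes-$ is the restriction of $\Psi_F$. So it is given by tensoring over $R[\Omega X]$ with a perfect module, on each component of $X$. This defines an exact functor
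\[\ell:\cL(X)\to\Loc(X)^\omega,\]
which commutes with push-down by the projection formula. Its kernel is the category of {\em acyclic} sheaves
\[\cW(X):=\{F\in\cL(X):\ \Gamma(X,F\otimes L)=0\mbox{ for all }L\in\Loc(X)\}.\]

\begin{thm}\label{thm:ass}
For a finite polyhedron $X$, the equivalence $\gamma_*$ identifies $K(\ell)$ with the assembly map. There is a fiber sequence
\[K(\cW(X))\to X_+\wedge K(R)\to K(\Loc(X)^\omega).\]
\end{thm}

\begin{proof}
By theorem \ref{thm:main}.1, $K(\ell)$ is a natural map from a homology theory, and it is an equivalence for a point. This characterizes assembly \cite{WW}.

For the fiber sequence, note that $X$ is a retract of an open set $U\subset\bR^N$. It suffices to treat the colimit over the compact polyhedra in $U$. We take $Y=pt$ in the notation of section 2, and let $\cW$ be the kernel of $\ell:\cG(U)\to\Loc(U)^\omega$. By (K1) we have to show that $\cG(U)/\cW\to\Loc(U)^\omega$ is an equivalence after idempotent completion.

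Let $\cP\subset\cG(U)$ be the thick subcategory generated by the constant sheaves on compact polyhedra. For a triangulated polyhedron $C$, the sheaves $R_\sigma$ on the closed simplices generate the perfect representations of the face poset. Indeed, $\Hom(R_\sigma,R_\tau)$ is $R$ for $\tau\subset\sigma$ and zero otherwise. The nerve of this poset is $C$. So inverting the maps $R_\sigma\to R_\tau$ gives $\Loc(C)^\omega$ up to idempotent completion, and this localization is $\ell$. Passing to the colimit, we see that the composite
\[\cP/(\cP\cap\cW)\stackrel{j}{\longrightarrow}\cG(U)/\cW\longrightarrow\Loc(U)^\omega\]
is an equivalence after idempotent completion. In particular $j$ is faithful on homotopy categories. It remains to show that $j$ is full, and that every object is a summand of one in its image.

Let $F\in\cG(U)$. For small $\eps$, the functor $\ell$ inverts $T_\eps F\to F$, by (\ref{eq:thick}) and the contractibility of the cube. So lemma \ref{lem:approx} gives a map $b:P'\to F$ with $P'\in\cP$ which is a split epimorphism in $\cG(U)/\cW$. This proves the statement on summands.

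A morphism in $\cG(U)/\cW$ between objects $P,Q\in\cP$ has the form $as^{-1}$, with $s:F\to P$ and $a:F\to Q$, where $\ell(s)$ is invertible. Choose $b:P'\to F$ as above. Then $\ell(sb)$ is a split epimorphism, so $sb$ has a section $t$ in $\cP/(\cP\cap\cW)$. Hence $s^{-1}=b\circ j(t)$, and $as^{-1}=(ab)\circ j(t)$ lies in the image of $j$.
\end{proof}

\begin{ex}[$h$-cobordisms]
Let $R$ be the sphere spectrum. Then $K(\Loc(X)^\omega)$ is Waldhausen's $A(X)$, in its nonconnective form. For a compact PL manifold $X$, the stable parametrized $h$-cobordism theorem \cite{WJR} identifies the underlying space of the fiber of assembly with the space of stable PL $h$-cobordisms on $X$. By theorem \ref{thm:ass}, {\em this space is homotopy equivalent to $\Omega^\infty K(\cW(X))$}.

Similarly, let $R=\bZ$ and let $X$ be aspherical with fundamental group $\pi$. Then the assembly map $B\pi_+\wedge K(\bZ)\to K(\bZ[\pi])$ is an equivalence, as the Farrell--Jones conjecture predicts, iff $K(\cW(X))=0$.
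\end{ex}

\begin{ex}[Constructible functions]\label{ex:chern}
Let $R$ be a field. The Grothendieck group of subanalytically constructible complexes on a compact real analytic manifold $X$ is the group of constructible functions \cite[theorem 9.7.1]{KS}. In contrast, theorem \ref{thm:main} gives $K_0(\cL(X))=H_0(X;\bZ)$. So only the Euler characteristics of the components survive in degree zero.

For instance, on the complex projective line the constant sheaf has the same class as two skyscraper sheaves. Therefore the Chern--Schwartz--MacPherson class has no additive extension to $\cL(X)$. The homology of $X$ appears in the higher $K$-groups instead.
\end{ex}

\begin{ex}[Sharpness]
Neither localization in theorem \ref{thm:main}.3 can be omitted. Let $R$ be a field.
\begin{enumerate}
\item For the Cantor set $X$ over a point, the objects of $\cL(X)$ have perfect global sections by lemma \ref{lem:crit}.1, hence finite support. But $\bH_0(X\to pt)$ is the group of all finitely additive $\bZ$-valued measures on $X$. So one has to pass to neighborhoods of the source.
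\item For the identity map of $S^2$, every locally constant complex with perfect stalks is a finite extension of shifts of the constant sheaf. So $\bS_0(id)=\bZ$, whereas $\bH_0(id)=\bZ\oplus K_2(R)$. So one has to sheafify on the target.
\end{enumerate}
\end{ex}

\end{document}
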